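\documentclass{amsart}
\usepackage[a4paper,margin=32mm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\newtheorem{question}[lem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\fil}{fill}
\DeclareMathOperator{\occ}{occ}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}

\begin{document}
\title[Stable commutator length and squares]{Stable commutator length bounds the commutator length of squares in free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $F$ be a free group. We prove that, for all $w\in[F,F]$, the commutator length of $w^2$ is bounded by an explicit function of the stable commutator length of $w$. By a theorem of Kharlampovich and Myasnikov, the square cannot be omitted.

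  It follows that the commutator length of $w$ is bounded in terms of that of any odd power of $w$, and that the torsion subgroup of the abelianization of the direct power $F^\infty$ has exponent $2$. This answers the question of Bartholdi, Fialkovski and Ivanov on $3$-torsion.
\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a free group. The \emph{commutator length} $\|w\|$ of $w\in[F,F]$ is the least number of commutators whose product is $w$, and its \emph{stable commutator length} is
\[\scl(w)=\lim_{m\to\infty}\|w^m\|/m=\inf_{m\ge1}\|w^m\|/m.\]
The latter is the value of a linear program of polynomial size~\cite{calegari}. The former asks for an integral solution, and is NP-hard to compute~\cite{heuer}. We show that, when $\scl(w)$ is bounded, only an obstruction of order $2$ can make $\|w\|$ large.

\subsection{Powers}
Culler~\cite{culler} computed $\|[x,y]^m\|=\lfloor m/2\rfloor+1$ for free generators $x,y$, and Bardakov~\cite{bardakov} conjectured that $\|w^m\|\ge\frac{m+1}2\|w\|$ always holds. Whether $\|w^m\|$ bounds $\|w\|$ at all is a question about torsion in the abelianization $H_1(F^\infty)$ of the unrestricted direct power of $F$, see Gaglione and Spellman~\cite{gs}.

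For squares the answer is negative: if $F$ is non-abelian, Kharlampovich and Myasnikov~\cite[Theorem~3]{km:genus} obtain $w_n\in[F,F]$ with $\|w_n\|\to\infty$ and $\|w_n^2\|$ bounded. Bartholdi, Fialkovski and Ivanov~\cite{bfi} found an explicit word with $\|w^2\|<\|w\|$. They ask in~\cite[\S3.3]{bfi} whether there is a sequence with $\|w_n\|\to\infty$ and $\|w_n^3\|$ bounded, that is, whether $H_1(F^\infty)$ has $3$-torsion. K\k{e}dra, Libman and Nie~\cite{kln} recently found an analogous phenomenon of order $2$ for the conjugation-invariant word norm.

Our main result treats all exponents at once:
\begin{mainthm}\label{thm:main}
  There is an absolute constant $C$ such that, with $\Phi(s)=\exp\exp\exp\big(C(1+s)^2\big)$, every $w$ in the derived subgroup of a free group satisfies
  \[2\scl(w)\le\|w^2\|\le\Phi(\scl(w)).\]
\end{mainthm}

The first inequality is trivial. The second fails for every function $\Phi$ if $w^2$ is replaced by $w$, by the result of Kharlampovich and Myasnikov. We deduce a corrected, qualitative form of Bardakov's conjecture, and a negative answer to the question on cubes:
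\begin{maincor}\label{cor:powers}
  For all $w\in[F,F]$ and $m\ge1$ we have $\|w^2\|\le\Phi(\|w^m\|/m)$. If $m$ is odd, then
  \[\|w\|\le\big(1+\Phi(\|w^m\|/m)\big)\cdot\|w^m\|.\]
  The torsion subgroup of $H_1(F^\infty)$ consists of the classes of the sequences in $[F,F]$ of bounded stable commutator length. For non-abelian $F$ it has exponent exactly $2$.
\end{maincor}

The \emph{square length} of $w$ is the least number of squares whose product is $w$; it is the analogue modulo $2$ of commutator length. It measures all that $\scl$ misses:
\begin{maincor}\label{cor:squares}
  Commutator length is bounded on a subset of $[F,F]$ if and only if both stable commutator length and square length are bounded on it.
\end{maincor}

\begin{maincor}\label{cor:other}
  If $G$ is elementarily equivalent to a non-abelian free group, for instance the fundamental group of a closed surface of Euler characteristic at most $-2$, then $\|w^2\|\le\Phi(\scl(w)+1)$ for all $w\in[G,G]$.

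  If $G$ is any torsion-free hyperbolic group, then for $w\in[G,G]$ the number $\|w^2\|$ is bounded in terms of $G$, $m$ and $\|w^m\|$.
\end{maincor}

\subsection{Method}
A factorization of $w^m$ gives a real combination of ideal triangles in the Cayley tree, of total mass about $4\scl(w)$, which accounts for the signed number of occurrences of every word in $w$. We examine these numbers scale by scale.

In~\S\ref{ss:counts} we convert them into commutators. The cost is bounded for each dyadic scale, and also for any range of scales on which a single integral combination works. In~\S\ref{ss:rounding} we round to half-integers a real combination that involves boundedly many rays. A count of subwords forces its non-integral part to look like a surface. This surface may be non-orientable, whence the factor $2$. The question on cubes is already settled at this point.

A bound on $\scl(w)$, however, does not bound $m$, so $w$ is not known to satisfy any equation of bounded size, and the mass may be spread over arbitrarily many triangles. We show in~\S\ref{ss:flips} that, whenever this diffuse part is visible at some scale, flips move a definite amount of it onto boundedly many rays.

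Several ideas have precedents. Our counts are Brooks' counting quasimorphisms~\cite{brooks}. Paying once per dyadic scale follows Cormode and Muthukrishnan's work on edit distance with moves~\cite{cm}, and our anchors are a variant of the synchronizing sets of Kempa and Kociumaka~\cite{kk}. Counting subwords through their branchings is classical, see~\cite{cassaigne}. Two-regular obstructions to rounding are familiar from measurable matchings~\cite{laczkovich,bks}, and Young~\cite{young} compares the filling volumes of a Euclidean cycle and of its multiples. The proof of Theorem~\ref{thm:main} uses none of these results.

\section{Counting subwords}\label{ss:counts}
Commutator length does not change on passing to a free factor, so we assume that $F$ has finite rank at least $2$. Let $T$ be its Cayley tree. All words are reduced. A \emph{ray} is a right-infinite word, or equivalently an end of $T$, and $x[j]$ is its prefix of length $j$. A \emph{line} is a bi-infinite word up to shift. We freely use the theorem of Fine and Wilf~\cite{fw}: if subwords of periods $p$ and $q$ overlap in at least $p+q$ letters, then their union has period $\gcd(p,q)$.

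Fix $1\ne w\in[F,F]$ and a number $K\ge1$ with $K>4\scl(w)$, and set
\[\eta=1/(2000K),\qquad\delta=\eta/100.\]
Implicit constants are absolute, and lengths are rounded to integers where necessary.

We shall also use the following \emph{rearrangement principle}: permuting the factors of a product of $r$ elements, and replacing them by conjugates, changes the product by at most $r$ commutators. Indeed $agb=ab\,g^h\,[g^h,h^{-1}b]$, where $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$, so the factors can be moved one at a time.

\subsection{Counts and tripods}
A \emph{count} is a real function $z$ on non-empty words such that $z(u^{-1})=-z(u)$ and $z(u)=\sum_cz(uc)$, where $c$ ranges over the letters that may follow $u$. Then also $z(u)=\sum_cz(cu)$. Two counts that agree in length $n$ agree in all shorter lengths, and
\[|z|_n=\sum_{|u|=n}|z(u)|\]
is non-decreasing in $n$. Writing $\occ(u,U)$ for the number of occurrences of $u$ in $U$, we have
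\begin{equation}\label{eq:average}
  (N-|u|+1)\,|z(u)|\le\sum_{|U|=N}|z(U)|\occ(u,U)\qquad\text{for }N\ge|u|.
\end{equation}

The element $w$ has an integral count $\kappa(w)$. Its value on $u$ is the number of occurrences of $u$ per period in the periodic line defined by the cyclic reduction of $w$, minus the same number for $u^{-1}$.

A \emph{tripod} is an ordered triple $\tau=(\xi_0,\xi_1,\xi_2)$ of distinct ends, up to the action of $F$. Its \emph{legs} are the rays $x_0,x_1,x_2$ read from its centre, and its six \emph{sides} are the lines $x_i^{-1}x_j$ with $i\ne j$. A side has sign $+$ if $j\equiv i+1\pmod 3$, and sign $-$ otherwise. Let $\kappa(\tau)(u)$ be the signed number of occurrences of $u$ in the sides that have the centre in their interior. This is a count, because the subwords that end at the centre cancel in pairs. We have $|\kappa(\tau)|_n\le6n$, and in length $n$ the count depends only on the first $n$ letters of the legs. We set $\kappa=0$ on triples with a repeated end.

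For vertices $p,q$ of $T$, put $\sigma(p,q)(u)=\occ(u,p^{-1}q)-\occ(u^{-1},p^{-1}q)$. In any given length,
\begin{equation}\label{eq:sigma}
  \kappa(\xi_0,\xi_1,\xi_2)=\sigma(p_0,p_1)+\sigma(p_1,p_2)+\sigma(p_2,p_0)
\end{equation}
as soon as each $p_i$ is far enough towards $\xi_i$. Hence $\kappa$ is alternating, and
\begin{equation}\label{eq:cocycle}
  \kappa(\xi_1,\xi_2,\xi_3)-\kappa(\xi_0,\xi_2,\xi_3)+\kappa(\xi_0,\xi_1,\xi_3)-\kappa(\xi_0,\xi_1,\xi_2)=0.
\end{equation}
We extend $\kappa$ linearly to \emph{combinations}, namely finite real linear combinations of tripods. The \emph{mass} $|v|$ of a combination is the sum of the absolute values of its coefficients.

\begin{lem}\label{lem:filling}
  For every $m\ge1$, the count $m\kappa(w)$ is a signed sum of the counts of at most $4\|w^m\|$ tripods. In particular $\kappa(w)=\kappa(f)$ for a combination $f$ with $|f|\le K$, and $|\kappa(w)|_n\le6Kn$ for all $n$.
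\end{lem}
\begin{proof}
  Let $h=w^m$ be a product of $g$ commutators, and let $\xi$ be an end with trivial stabilizer. Work in a given length $n$, take a vertex $p$ far towards $\xi$, and set $q(x)=\sigma(p,xp)$. Then $q(x^{-1})=-q(x)$, and by~\eqref{eq:sigma} we have $q(x)+q(y)-q(xy)=\kappa(\xi,x\xi,xy\xi)$ for any prescribed finite set of pairs $x,y$. As $h$ is a product of $4g$ factors that are inverse in pairs, $q(h)$ is a signed sum of the counts of $4g-1$ triples, which do not depend on $n$. Finally, if $r$ is a vertex far towards the attracting end $h^+$ of $h$, then
  \[\kappa(\xi,h\xi,h^+)=q(h)+\sigma(p,h^{-1}r)-\sigma(p,r)=q(h)-m\kappa(w).\qedhere\]
\end{proof}

\subsection{From counts to commutators}
Let $\mathcal C$ be the abelian group generated by symbols $\langle g\rangle$ for $g\in F$, with relations $\langle g^h\rangle=\langle g\rangle$ and $\langle g^k\rangle=k\langle g\rangle$ for $k\in\Z$. It is free, with one generator for each conjugacy class of maximal cyclic subgroups. For $c\in\mathcal C$, let $\fil(c)$ be the least number of terms $\langle g\rangle+\langle h\rangle-\langle gh\rangle$ whose sum is $c$, or $\infty$ if there is no such sum. This function is symmetric and subadditive.

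\begin{lem}\label{lem:fill}
  For $g\in[F,F]$ we have $\|g\|\le3\fil\langle g\rangle+1$.
\end{lem}
\begin{proof}
  Suppose $\langle g\rangle=\sum_{i=1}^N\langle g_i\rangle+\langle h_i\rangle-\langle g_ih_i\rangle$. The classes of the $3N+1$ factors of $g^{-1}\prod_ig_i\cdot h_i\cdot(g_ih_i)^{-1}$ sum to $0$ in $\mathcal C$. After conjugating and permuting these factors, their product is therefore trivial. Apply the rearrangement principle.
\end{proof}

Let $m$ be a power of $2$. The vertices of the graph $D_m$ are the words of length $2m$ up to inversion, that is, the $F$-orbits of unoriented segments of length $2m$ in $T$. Each word $e$ of length $2m+1$ is an oriented edge from its prefix to its suffix, with reverse $e^{-1}$, and its \emph{label} is its middle letter. Longer words spell paths in $D_m$, and every count defines a $1$-cycle in $D_m$.

We choose on each segment of length $2m$ a vertex, its \emph{anchor}. The group $F$ acts freely on these segments, so all choices can be made equivariantly. For $m\le2$ the anchor is the midpoint. For $m\ge4$, call a word \emph{repetitive} if it has a period at most $m/4$. A \emph{boundary word} is a non-repetitive word of length $m$ whose prefix or suffix of length $m-1$ is repetitive. Order the words of length $m$, up to inversion, uniformly at random subject to the boundary words coming first. Choose also, equivariantly, on each axis in $T$ one orbit of vertices under the stabilizer of that axis.
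\begin{itemize}
\item A repetitive segment lies on a unique axis of period at most $m/4$. Its anchor is one of its vertices in the chosen orbit.
\item In any other segment, consider the occurrences of the least subword of length $m$ and of its inverse. The anchor is the midpoint of such an occurrence, as close as possible to the midpoint of the segment.
\end{itemize}

For an edge $e$, let $\tilde e\in F$ be the word read from the anchor of its prefix to the anchor of its suffix. Call $e$ a \emph{jump} unless its endpoints are both repetitive, or are both non-repetitive and $\tilde e=1$. For $m\le2$ all edges are jumps.

\begin{lem}\label{lem:jumps}
  \textup{(1)} The expected number of jumps on the path spelled by a word of length at most $10m$ is $O(1)$.

  \textup{(2)} If a closed walk $e_1\cdots e_\ell$ in $D_m$ has label $g$ and contains $j$ jumps, then \[\fil\Big(\sum_i\langle\tilde e_i\rangle-\langle g\rangle\Big)\le2j.\]
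\end{lem}
\begin{proof}
  (1) Assume $m\ge4$. Distinct maximal repetitive subwords of length at least $m-1$ overlap in fewer than $m/2$ letters, so the word has $O(1)$ of them. It therefore has $O(1)$ occurrences of boundary words, and $O(1)$ edges with exactly one repetitive endpoint.

  A non-repetitive segment without boundary words has no repetitive subword of length $m$. Equal subwords of length $m$ then start more than $m/4$ apart. So there are at least $m/8$ different ones up to inversion, and a given one is least with probability at most $8/m$. It also follows that, in every non-repetitive segment, the least subword and its inverse have $O(1)$ occurrences.

  When a non-repetitive segment slides by one step, this set of occurrences changes only if the subword that leaves was least or the subword that enters is least. This happens $O(1)$ times on average. In between, the anchor moves monotonically through a set of $O(1)$ vertices.

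  (2) The product of the $\tilde e_i$ is conjugate to $g$. Between consecutive jumps, either all $\tilde e_i$ are trivial, or the walk follows one axis and all $\tilde e_i$ are powers of one element. In both cases the sum of their classes is the class of their product. At most $2j$ factors remain to be multiplied.
\end{proof}

For an integral count $z$, set $\pi_m(z)=\sum z(e)\langle\tilde e\rangle\in\mathcal C$, the sum running over one edge of $D_m$ from each pair $\{e,e^{-1}\}$. This is additive in $z$.

\begin{lem}\label{lem:step}
  For every integral count $z$ we have $\E\fil(\pi_{2m}(z)-\pi_m(z))=O(|z|_{8m}/m)$.
\end{lem}
\begin{proof}
  Decompose the cycle $z$ of $D_{2m}$ into closed walks that use each edge $e$ exactly $\max(z(e),0)$ times. Trimming $m$ letters from both ends of every word maps them to closed walks in $D_m$, with the same labels, whose sum is the cycle $z$ of $D_m$. By~\eqref{eq:average} with $N=8m$ and Lemma~\ref{lem:jumps}(1), the expected total number of jumps on both families of walks is $O(|z|_{8m}/m)$. Apply Lemma~\ref{lem:jumps}(2) to both families.
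\end{proof}

For $t\ge1$ let $c_t=\pi_m(2\kappa(w))$, where $m$ is the power of $2$ with $m\le t<2m$. Define a pseudometric on scales by
\[\Delta(a,b)=\E\fil(c_a-c_b).\]
We have $c_1=0$, because $w\in[F,F]$. If $m\ge4|w|$, then the closed walk spelled by $w$ has no jumps, so $c_{8|w|}=\langle w^2\rangle$. Lemma~\ref{lem:fill} gives
\begin{equation}\label{eq:goal}
  \|w^2\|\le3\Delta(1,8|w|)+1,
\end{equation}
while Lemmas~\ref{lem:filling} and~\ref{lem:step} give
\begin{equation}\label{eq:short}
  \Delta(a,b)=O\big(K\log(2b/a)\big)\qquad\text{for }a\le b.
\end{equation}
Our task is to remove the logarithm.

\subsection{Polygons}
A \emph{polygon system} of size $R$ and width $a$ is a list of $R$ lines $x_i^{-1}h_iy_i$ with $1\le|h_i|\le a$, in which the rays $y_i$ are a permutation of the rays $x_i$. Let $\beta(u)$ be the number of occurrences of $u$ in these lines that contain a letter of $h_i$, minus the same number for $u^{-1}$. The condition on the rays makes $\beta$ a count.

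\begin{lem}\label{lem:polygon}
  Let $\beta$ be the count of a polygon system of size $R$ and width $a$. If $|2\kappa(w)-\beta|_n\le n/10$ for all $n\in[a,b]$, then $\Delta(a,b)=O(K+R)$.
\end{lem}
\begin{proof}
  Put $z=2\kappa(w)-\beta$, and let $a\le n\le b/2$. A word $u$ of length $n$ with no period at most $n/4$ occurs at most $4$ times in a word of length $2n$. By~\eqref{eq:average} we get $|z(u)|<1$, hence $z(u)=0$. Words of length $n$ that have a period at most $n/4$ are determined by their first $\lceil n/2\rceil$ letters, so $|z|_n=|z|_{\lceil n/2\rceil}$. By induction, $|z|_n\le a$ for all $n\le b/2$. Summing Lemma~\ref{lem:step} over a geometric series, we see that the $\pi_m(z)$ with $a/2<m\le b/16$ differ by elements of expected fill $O(1)$.

  For $m>a/2$, the cycle $\beta$ of $D_m$ is the sum of the paths spelled by the words $x_i[2m]^{-1}h_iy_i[2m]$. These paths join up into closed walks, whose labels are conjugate to the products of the $h_i$ along the cycles of the permutation. By Lemma~\ref{lem:jumps}, $\pi_m(\beta)$ is within expected fill $O(R)$ of an element independent of $m$. The remaining range $[b/16,b]$ is handled by~\eqref{eq:short}.
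\end{proof}

\section{Rounding}\label{ss:rounding}
For a set $X$ of rays, write $B(a,X)=\{gx:|g|\le a,\ x\in X\}$. Let $\Omega(a,X)$ be the union of $B(a,X)$ and of the set of all rays $g\alpha^\infty$ with $\alpha$ cyclically reduced and $|g|,|\alpha|\le a$.

\begin{prop}\label{prop:rounding}
  Let $1\le a\le b$ and $|X|\le k$. Let $v$ be a combination of mass at most $K$ whose legs lie in $\Omega(a,X)$, and assume $|\kappa(w)-\kappa(v)|_n\le\delta n$ for all $n\in[a,b]$. Then $\Delta(a,b)=O(3^kK\log2K)$.
\end{prop}

The proof is by induction on $k$ and occupies this section. By changing the rays of $X$ after their first $2b$ letters, we may assume that they have trivial stabilizers and lie in distinct $F$-orbits.

\subsection{Separating the legs}
Set $a_0=a$. For $i=0,1,2$, let $a_{i+1}$ be the least integer $\ge10a_i$ such that any two distinct rays in $\Omega(10a_i,X)$ differ within their first $a_{i+1}$ letters. We first treat the three ranges $[a_i,a_{i+1}]\cap[a,b]$.

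Write $s=10a_i$. If $a_{i+1}\le100s$, we use~\eqref{eq:short}. Otherwise two distinct rays $gx,g'x'\in\Omega(s,X)$ share $a_{i+1}-1$ letters. Distinct rays in $\Omega(s,\emptyset)$ differ within $3s$ letters, so we may assume $x'\in X$; in particular this case does not arise if $k=0$. Put $t=g'^{-1}g$.

If $x\ne x'$, set $x''=tx$. If $x=x'$, then $t\ne1$, and $t^{-1}$ moves the last common vertex of $x$ and $tx$ by at most $|t|$. That vertex is thus within $|t|$ of the axis of $t$, and we let $x''$ be the end of the axis towards which $x$ runs.

In both cases $x''\in\Omega(3s,X\setminus\{x'\})$, and $x''$ shares at least $a_{i+1}-10s$ letters with $x'$. Replace $x'$ by $x''$ in the legs of $v$. The new legs lie in $\Omega(4s,X\setminus\{x'\})$, and their first $a_{i+1}/2$ letters are unchanged. So the induction hypothesis applies to $[4s,\min(b,a_{i+1}/2)]$, and~\eqref{eq:short} to the rest of the range.

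It now suffices to prove, for the original $v$ and when $a_3\le b$, that $\Delta(a_3,b)=O(K\log2K)$.

\subsection{Counting windows}
Let $\mathcal G$ be the set of lines that are sides of tripods of $v$. On each $\gamma\in\mathcal G$ choose the centre of one such tripod as \emph{base point}, the same for $\gamma$ and $\gamma^{-1}$; note that $\gamma\ne\gamma^{-1}$.

Any other centre on $\gamma$ is within $4a$ of the base point, possibly after shifting $\gamma$ along itself. Indeed, if an end of $\gamma$ is in the orbit of $x\in X$, then the two centres see it as $gx$ and $g'x$ with $|g|,|g'|\le a$, and so are at most $2a$ apart. Otherwise $\gamma$ has a period at most $a$ from distance $a$ onwards, on both sides of both centres. If these are more than $4a$ apart, then all of $\gamma$ has a period at most $a$.

Let $o(\gamma)$ be the $F$-orbit of the right end of $\gamma$. In each such orbit $o$ choose a ray $x_o$: either a ray of $X$ with its first $2a$ letters deleted, or a periodic ray. We may then write
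\[\gamma=x_{o(\gamma^{-1})}^{-1}\,h_\gamma\,x_{o(\gamma)},\qquad|h_\gamma|\le6a,\qquad h_{\gamma^{-1}}=h_\gamma^{-1},\]
with the base point in the interior of $h_\gamma$.

Fix $n\ge a_3$. A \emph{window} of $\gamma$ is an occurrence of a subword of length $n$ that contains a letter of $h_\gamma$. For $\mathcal S\subseteq\mathcal G$, let $\deg_{\mathcal S}(u)$ be the number of windows of lines in $\mathcal S$ that spell $u$, and let $\deg_{\mathcal S}(o)$ be the number of $\gamma\in\mathcal S$ with $o(\gamma)=o$. The next lemma is the source of the exponent $2$.

\begin{lem}\label{lem:count}
  For every $\mathcal S\subseteq\mathcal G$, summing over words and orbits of positive degree, we have
  \[\sum_u(\deg_{\mathcal S}(u)-2)+n\sum_o(\deg_{\mathcal S}(o)-2)\le5a_3|\mathcal S|.\]
\end{lem}
\begin{proof}
  We begin with an observation. \emph{Suppose that a ray $\xi$ is a suffix of $\gamma'\in\mathcal G$, and that for some letter $c$ the ray $c\xi$ is a suffix of $\gamma\in\mathcal G$ but not of $\gamma'$. Then these occurrences of $\xi$ may be chosen to start within $a_2$ of the base points.}

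  To see this, place $\gamma,\gamma'$ in $T$ so that they merge at the start of $\xi$. If $\xi$ is in the orbit of a ray of $X$, the base points are at most $2a$ apart. Seen from either of them, both left ends lie in $\Omega(10a,X)$, so the lines merge within distance $a_1$.

  Otherwise let $\lambda$ be the axis with the same right end. By the same argument, each of $\gamma,\gamma'$ equals $\lambda$ or merges with it within $a_1$ of its base point. If $\xi$ does not lie on $\lambda$, these two merging points coincide. The base points are then at most $2a_1$ apart, both left ends lie in $\Omega(10a_1,X)$, and $\gamma,\gamma'$ merge within distance $a_2$. If $\xi$ lies on $\lambda$, then it is periodic and occurs in $\gamma'$ within $2a$ of the base point. Moreover $c\xi$ is not periodic, since it is not a suffix of $\gamma'$, so $\xi$ starts where $\gamma$ merges with $\lambda$. This proves the observation.

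  Let $r$ and $p$ be the numbers of orbits and of words of positive degree. For each orbit $o$, order the lines $\gamma\in\mathcal S$ with $o(\gamma)=o$, putting the periodic line first if there is one. A line other than the first has a non-periodic suffix, so its sufficiently long suffixes are not suffixes of any earlier line. Let $\xi$ be its longest suffix that is a suffix of an earlier line, and let $c$ be the preceding letter.

  We obtain $|\mathcal S|-r$ distinct pairs $(c,\xi)$. For each of these rays $\xi$, the first line that has $\xi$ as a suffix provides one more letter preceding $\xi$, different from all the corresponding $c$. By the observation, all these occurrences start within $a_2$ of the base points. In particular the rays $\xi$ lie in $\Omega(10a_2,X)$, so distinct ones differ within $a_3$ letters.

  Consider the rooted tree of all suffixes of the words of positive degree, in which the children of $u$ are its one-letter extensions to the left. It has $p$ leaves. For $a_3\le j\le n-a_3$ the words $\xi[j]$ are distinct vertices of this tree, and $\xi[j]$ has more children than there are pairs $(c,\xi)$. Therefore
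  \[p\ge(|\mathcal S|-r)(n-2a_3).\]
  The left-hand side of the lemma is at most $|\mathcal S|(n+6a)-2p+n(|\mathcal S|-2r)$, and the result follows.
\end{proof}

\subsection{Half-integers}
For $\gamma\in\mathcal G$, let $v_\gamma$ be the signed sum of the coefficients of $v$ over all sides equal to $\gamma$. Each leg is the right half of two sides of opposite signs, so
\[v_{\gamma^{-1}}=-v_\gamma,\qquad\sum_{o(\gamma)=o}v_\gamma=0,\qquad\sum_\gamma|v_\gamma|\le6K.\]
At most $48K$ of the $v_\gamma$ are at distance $\ge1/8$ from $\Z$. We may thus choose $\theta\in[1/6,1/4]$ at distance more than $\eta$ from all the numbers $\dist(v_\gamma,\Z)$. For $N\in\Z$, put $\rho(t)=2N$ if $|t-N|<\theta$, and $\rho(t)=2N+1$ if $N+\theta\le t\le N+1-\theta$. Then $\rho$ is odd, $\rho(t+1)=\rho(t)+2$, and $\rho$ is constant on the $\eta$-neighbourhood of every $v_\gamma$. Set $\psi(t)=\min(\dist(t,\Z),\eta)$.

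\begin{lem}\label{lem:round}
  Let $t_1,t_2,\dots$ be a finite list of numbers $v_\gamma$, possibly empty or with repetitions, and let $N\in\Z$. Put
  \[\varepsilon=\sum t_i-N,\qquad E=\sum\psi(t_i)-2\max\psi(t_i)+|\varepsilon|,\qquad D=\sum\rho(t_i)-2N,\]
  where an empty maximum is $0$. Then $|D|\le3E/\eta$, and $D=0$ if $E<\eta$.
\end{lem}
\begin{proof}
  Pad the list with zeros, and translate by integers so that $1/2\ge|t_1|\ge|t_2|\ge\cdots$. As $\psi$ is even and subadditive, $E\ge0$. From $|\rho(t)-2t|\le\psi(t)/\eta$ we get $|D|\le(E+2\eta)/\eta$, which suffices if $E\ge\eta$.

  Suppose $E<\eta$. If $|t_2|\ge\eta$, then $\sum_{i\ge3}|t_i|+|\varepsilon|<\eta$. So $\rho(t_i)=0$ for $i\ge3$, and $\rho(t_1)=\rho(N-t_2)=2N-\rho(t_2)$. If $|t_2|<\eta$, then $\sum_{i\ge2}|t_i|+|\varepsilon|<2\eta$. So $\rho(t_i)=0$ for $i\ge2$, and $\rho(t_1)=2N$. In both cases $D=0$.
\end{proof}

Let $n\in[a_3,b]$. For each word $u$ of length $n$, take the list with one entry $v_\gamma$ for every window of $\gamma$ that spells $u$, and take $N=\kappa(w)(u)$. This defines $\varepsilon_u,E_u,D_u$. All centres are within $4a$ of the base points, so our hypothesis gives $\sum_u|\varepsilon_u|\le\delta n+O(Ka)$. For each orbit $o$, take the list of the $v_\gamma$ with $o(\gamma)=o$, and take $N=0$. This defines $E_o,D_o$, and here $\varepsilon=0$.

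Apply Lemma~\ref{lem:count} to $\mathcal S=\{\gamma:\psi(v_\gamma)>s\}$ and integrate over $s>0$. We obtain
\[\sum_u(E_u-|\varepsilon_u|)+n\sum_oE_o\le5a_3\sum_\gamma\psi(v_\gamma)\le30Ka_3.\]
Hence there is $a'=O(K^2a_3)$, with $a'\ge a_3$, such that
\[\sum_uE_u+n\sum_oE_o\le2\delta n\qquad\text{for all }n\in[a',b].\]
If $a'>b$, we are done by~\eqref{eq:short}. Otherwise every $E_o$ is less than $\eta$, so every $D_o$ vanishes. Taking $\rho(v_\gamma)$ copies of each $\gamma$ with $\rho(v_\gamma)>0$, we therefore get a polygon system of size $O(K)$ and width $6a$. Its count $\beta$ satisfies
\[|2\kappa(w)-\beta|_n=\sum_u|D_u|\le6\delta n/\eta\le n/10\qquad\text{for all }n\in[a',b].\]
Lemma~\ref{lem:polygon} gives $\Delta(a',b)=O(K)$, and~\eqref{eq:short} gives $\Delta(a_3,a')=O(K\log2K)$. We have used the induction hypothesis at most three times, and Proposition~\ref{prop:rounding} is proved.\qed

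\begin{rem}\label{rem:fixed}
  Take $K=4\|w^m\|+1$, let $v$ be the combination given by Lemma~\ref{lem:filling} for the exponent $m$, and let $X$ be its set of legs. With~\eqref{eq:goal} we get $\|w^2\|\le2^{O(\|w^m\|)}$ for all $m\ge1$. This already rules out odd torsion in $H_1(F^\infty)$.
\end{rem}

\section{Concentrating the mass}\label{ss:flips}
We now consider combinations $v+d$ in which the legs of $v$ are controlled and the \emph{diffuse part} $d$ is arbitrary. The following proposition says that $d$ can be made lighter whenever its count is not negligible. In this section, \emph{few} means at most $(2kK)^{O(1)}$.

\begin{prop}\label{prop:flips}
  Let $|X|\le k$ with $k\ge1$, and let $v,d$ be combinations with $|v|+|d|\le K$, the legs of $v$ lying in $B(a,X)$. Assume that $\kappa(v+d)=\kappa(w)$ in length $n$, that $|\kappa(d)|_n>\delta n$, and that $m=\lfloor\delta n/(500K)\rfloor$ is at least $10a$.

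  Then there are $a=s_0\le s_1\le\dots\le s_6=m$, a set $X'$ of few rays, and, for each $i$ with $s_{i+1}\ge4s_i$, combinations $v',d'$ such that:
  \begin{enumerate}
  \item $\kappa(v'+d')=\kappa(w)$ in length $s_{i+1}/2$;
  \item $|v'|+|d'|\le K$ and $|d'|\le|d|-\delta/24$;
  \item the legs of $v'$ lie in $B(O(s_i),X')$.
  \end{enumerate}
\end{prop}

We prove this in the next three subsections. Note that $n/m=O(K^2)$. As before, a word is \emph{repetitive} if it has a period at most $m/4$.

\subsection{Model lines}
A \emph{model line} is an oriented geodesic in $T$ with a marked vertex, its \emph{junction}, from which both its rays lie in $B(a,X)$. The \emph{position} of a vertex on it is its signed distance to the junction. Each of the two parts at distance at least $2a$ from the junction spells a part of a ray of $X$, with positions shifted by at most $a$. We call these parts \emph{clean}.

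A word of length $n$ is \emph{covered} if it is spelled on a model line within distance $n$ of the junction. All words of length $n$ in the support of $\kappa(v)$ are covered. We enlarge $X$ twice, each time by few rays.

First, let $u$ be a non-repetitive word of length $n$ with $\kappa(w)(u)\ne0$. It occurs at most $5n/m$ times in any word of length $2n$. Draw a word $U$ of length $2n$ with probability proportional to $|\kappa(w)(U)|$. By~\eqref{eq:average}, integrality, and $|\kappa(w)|_{2n}\le12Kn$, it contains $u$ with probability at least $m/(60Kn)$. After few independent draws, the expected sum of $|\kappa(w)(u)|$ over the non-repetitive words that were missed is at most $\delta n/8$. Fix an outcome achieving this bound, extend each drawn word to a line, and add to $X$ the two rays issuing from its midpoint. Then
\begin{equation}\label{eq:cover}
  \sum|\kappa(d)(u)|\le\delta n/8,
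\end{equation}
the sum being over the words of length $n$ that are neither covered nor repetitive.

Second, the first $2n$ letters of the rays of $X$ contain few maximal repetitive subwords of length at least $m$. For each of them, with primitive period $\alpha$, add $\alpha^\infty$ and $(\alpha^{-1})^\infty$ to $X$. Now every repetitive word of length $m$ among the first $2n$ letters of a ray of $X$ extends to a periodic model line. The junction of such a line can be moved by any multiple of its period.

\subsection{Flips}
As $\kappa$ is alternating, we may assume that the coefficients of $d$ are positive. Form a directed multigraph on the words of length $n$ as follows. For each tripod of $d$, with legs $x_0,x_1,x_2$, each $i\in\Z/3$ and each $0<j<n$, draw an arrow
\[x_{i+1}[n-j]^{-1}\,x_i[j]\ \longrightarrow\ x_{i+2}[n-j]^{-1}\,x_i[j],\]
weighted by the coefficient of the tripod. The net inflow at $u$ is exactly $\kappa(d)(u)$. Decompose this flow into cycles and simple paths, the paths leading from words with $\kappa(d)<0$ to words with $\kappa(d)>0$. The paths have total weight $|\kappa(d)|_n/2>\delta n/2$.

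Discard the paths that use an arrow with $j<10m$ or $n-j<10m$; their weight is at most $60Km\le\delta n/8$. Discard also those with an endpoint that is neither covered nor repetitive. By~\eqref{eq:cover}, the remaining paths have weight at least $\delta n/4$.

Let $u_0\to\dots\to u_r$ be one of them. All its words have the same suffix of length $10m$. So the distinct words $u_0,u_r$ are not both repetitive, and one of them is covered. If the other is repetitive, then the common suffix contains a clean repetitive word of length $m$, and the other is covered as well.

Place all the $u_\ell$ in $T$ so that they end at the same vertex. Let $\gamma_0,\gamma_r$ be model lines covering $u_0,u_r$, with left ends $\xi_0,\xi_r$, and let $\zeta$ be the right end of $\gamma_0$. For $0<\ell<r$, extend $u_\ell$ arbitrarily to the left, to an end $\xi_\ell$. Up to a cyclic permutation, the legs of $(\zeta,\xi_{\ell-1},\xi_\ell)$ have the same first $10m$ letters as the legs of the tripod of the $\ell$th arrow. By~\eqref{eq:cocycle},
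\[\sum_{\ell=1}^r\kappa(\zeta,\xi_{\ell-1},\xi_\ell)=\kappa(\zeta,\xi_0,\xi_r)+\sum_{\ell=2}^r\kappa(\xi_0,\xi_{\ell-1},\xi_\ell).\]
Thus, in length $10m$, the $r$ tripods of the path can be exchanged for $r-1$ tripods and the \emph{ear} $(\zeta,\xi_0,\xi_r)$.

Make this exchange for every remaining path, with coefficient $1/(3n)$ times the weight of the path. A tripod has fewer than $3n$ arrows, so we never remove more than its coefficient in $d$. We obtain a combination $e$ of ears, of mass $M\ge\delta/12$, and a combination $d_1$ with
\begin{equation}\label{eq:flipped}
  |d_1|\le|d|-M,\qquad\kappa(v+e+d_1)=\kappa(w)\text{ in length }10m.
\end{equation}

\subsection{Ears}
It remains to control the legs of the ears.

\begin{lem}\label{lem:shifts}
  Given words $y,y'$ and $s\ge1$, there are three numbers with the following property. If at most $s$ initial letters are deleted from each word, then the first difference between the resulting words, if there is one, occurs within $O(s)$ of one of these numbers.
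\end{lem}
\begin{proof}
  The first number is $0$. If the first difference occurs after more than $10s$ letters, its position is determined up to $s$ by the relative shift of the words. We are done if this happens for at most one shift. If it happens for two shifts, then $y$ and $y'$ both have a period $p\le2s$ between positions $3s$ and $8s$. Let this period persist up to positions $L$ and $L'$ respectively. For every shift giving more than $10s$ common letters, the first difference is then within $O(s)$ of $\min(L,L')$, except for the one shift that aligns $L$ with $L'$.
\end{proof}

Extend each $x\in X$ to a bi-infinite word $\bar x$, periodic if $x$ is. We construct a symmetric set $P\ni0$ of few integers, which depends on $X,a,n$ but not on the ear under consideration. A vertex is \emph{pinned} on a model line if its position is within $O(a)$ of $P$. We enlarge $P$, and the implicit constant, a bounded number of times.

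\begin{lem}\label{lem:pinned}
  Let $p$ be a common vertex of two model lines, pinned on both. Suppose that, followed leftwards from $p$, the lines separate at $c$. Then, after enlarging $P$, the vertex $c$ is pinned on both.
\end{lem}
\begin{proof}
  Along the common part, the positions on the two lines differ by a constant within $O(a)$ of $P-P$. After enlarging $P$, the common vertices within $2a$ of either junction are therefore pinned on both lines. So we may assume that $c$ is not such a vertex and, moving $p$ towards $c$, that $[c,p]$ is clean on both lines. Up to and including their first difference, the two words read leftwards from $p$ are then obtained by deleting $O(a)$ initial letters from two members of a list of few rays, read on the words $\bar x$. Apply Lemma~\ref{lem:shifts} to all pairs from this list.
\end{proof}

Consider an ear, with model lines $\gamma_0,\gamma_r$. Its centre $c$ is the vertex where they separate on the left. Their common segment of length $10m$ contains a segment of length $3m$ that is clean on both. The latter contains a segment $J$ of length $m$ that starts at a multiple of $m$ in the ray of $X$ spelled by $\gamma_0$. Thus $J$ spells one of few words, and we may take its endpoints to be pinned on $\gamma_0$.

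If $J$ is not repetitive, then it and its inverse have few occurrences in the first $2n$ letters of the rays of $X$. So we may take its endpoints to be pinned on $\gamma_r$ too. By Lemma~\ref{lem:pinned}, $c$ is pinned on both lines. We set $q=0$.

If $J$ is repetitive, let $\lambda$ be the periodic model line through $J$, and let $\gamma\in\{\gamma_0,\gamma_r\}$. On $\gamma$, the segment $J$ comes from one of few maximal repetitive subwords of the rays of $X$. The vertex $4a$ letters after the start of this subword gives a common vertex of $\gamma$ and $\lambda$. We may take it to be pinned on $\gamma$, and also on $\lambda$ for a suitable choice of junction. By Lemma~\ref{lem:pinned}, the vertex where $\gamma$ leaves $\lambda$ on the left, if it exists, is pinned on $\gamma$ and on $\lambda$.

If $\gamma_0$ and $\gamma_r$ leave $\lambda$ at the same vertex, Lemma~\ref{lem:pinned} shows that $c$ is pinned on both, and we set $q=0$. Otherwise one of them leaves $\lambda$ first, at $c$. We may assume that it is $\gamma_0$, since the first $10m$ letters of the leg towards $\zeta$ lie on both lines. Then $c$ is pinned on $\gamma_0$ and on $\lambda$. The leg along $\gamma_r$ follows $\lambda$ for some length $q\le\infty$, and if $q$ is finite it then reaches a vertex pinned on $\gamma_r$.

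The three \emph{critical lengths} of the ear are $q$ and the distances from $c$ to the junctions of $\gamma_0$ and $\gamma_r$. Let $X'$ be the set of rays read on the words $\bar x$, in either direction, from the positions in $P$. It has few elements and contains $X$.

Suppose that $a\le s\le s'\le m$, and that the ear has no critical length in the open interval $(s,s')$. \emph{We claim that each of its legs has its first $s'-2a$ letters in common with a ray in $B(O(s),X')$.} If $q\ge s'$, then the leg along $\gamma_r$ follows $\lambda$ from a pinned vertex for $s'$ letters, as required. In all other cases the leg follows a model line from a position within $O(s)$ of $P$. If the junction of that line is within $s$ of $c$, then the ray along the line lies in $B(s+a,X)$. If not, the junction is at distance at least $s'$, so the first $s'-2a$ letters are clean and are read on some $\bar x$ from a position within $O(s)$ of $P$. This proves the claim.

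Give each critical length the mass of its ear, so that the total is $3M$. Choose $a=s_0\le\dots\le s_6=m$ so that each open interval $(s_i,s_{i+1})$ has mass at most $M/2$. Given $i$ with $s_{i+1}\ge4s_i$, form $d'$ by adding to $d_1$ the ears that have a critical length in this interval. Form $v'$ by adding to $v$ the other ears, with their legs replaced by the rays given by the claim. Since $s_{i+1}-2a\ge s_{i+1}/2$, properties (1)--(3) follow from~\eqref{eq:flipped}. This proves Proposition~\ref{prop:flips}.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
We prove the following statement by induction on $j\ge0$.

\emph{Let $1\le a\le b$ and $|X|\le k$. Let $v,d$ be combinations with $\kappa(v+d)=\kappa(w)$ in length $b$, with $|v|+|d|\le K$ and $|d|\le j\delta/24$, and with the legs of $v$ in $B(a,X)$. Then $\Delta(a,b)$ is bounded in terms of $j$, $k$ and $K$.}

If $|\kappa(d)|_n\le\delta n$ for all $n\in[a,b]$, which is the case when $j=0$, this is Proposition~\ref{prop:rounding}. Otherwise let $n\in[a,b]$ be the largest integer with $|\kappa(d)|_n>\delta n$. Proposition~\ref{prop:rounding} handles the range $[n+1,b]$. If $\lfloor\delta n/(500K)\rfloor<10a$, then~\eqref{eq:short} handles the rest.

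If not, apply Proposition~\ref{prop:flips}. The induction hypothesis, for $j-1$ and $X'$, applies to each non-empty range $[O(s_i),s_{i+1}/2]$. What remains of $[a,b]$ is a bounded number of ranges whose endpoints have ratio $O(K^2)$, and these are handled by~\eqref{eq:short}. The statement follows.

Now take $K=4\scl(w)+1$, $a=1$, $b=8|w|$, $k=1$ and $v=0$, and let $d$ be the combination $f$ of Lemma~\ref{lem:filling}. The induction has depth $j=\lceil24K/\delta\rceil=O(K^2)$. Each step creates at most six ranges and replaces $k$ by $(2kK)^{O(1)}$, so $k$ never exceeds $\exp\exp(O(K^2))$. By Proposition~\ref{prop:rounding},
\[\Delta(1,8|w|)\le\exp\exp\exp(O(K^2)),\]
and~\eqref{eq:goal} concludes the proof.\qed

\section{Consequences}
\subsection{Proofs of the corollaries}
\begin{proof}[Proof of Corollary~\ref{cor:powers}]
  The first inequality follows from $\scl(w)\le\|w^m\|/m$. For odd $m$ we have $\|w\|\le\|w^m\|+\frac{m-1}2\|w^2\|$. Duncan and Howie~\cite{dh} prove $\scl(w)\ge1/2$ for $w\ne1$, so $m\le2\|w^m\|$, and the second inequality follows.

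  A sequence lies in the derived subgroup of $F^\infty$ if and only if its terms lie in $[F,F]$ and have bounded commutator length. If $(w_n^m)$ is such a sequence, then $w_n\in[F,F]$ and $\scl(w_n)$ is bounded. Conversely, if $\scl(w_n)$ is bounded, then $(w_n^2)$ is such a sequence by Theorem~\ref{thm:main}. The torsion subgroup is non-trivial by~\cite[Theorem~3]{km:genus}.
\end{proof}

In Calegari's variant of the question, recorded in~\cite[\S3.3]{bfi}, the cube is replaced by a product of three conjugates of $w$. By the rearrangement principle this changes commutator length by at most $3$. So a bound on the commutator length of such a product also bounds $\|w\|$.

\begin{proof}[Proof of Corollary~\ref{cor:squares}]
  One direction follows from $\scl(w)\le\|w\|$ and $[u,v]=u^{-2}(uv^{-1})^2v^2$. Conversely, let $w=u_1^2\cdots u_s^2\in[F,F]$, and put $u=u_1\cdots u_s$. By the rearrangement principle, $u^2$ and $w$ differ by at most $2s$ commutators. Hence $u\in[F,F]$ and $\|u^{2m}\|\le\|w^m\|+2sm$ for all $m$. Theorem~\ref{thm:main} gives $\|w\|\le\Phi(\scl(w)/2+s)+2s$.
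\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:other}]
  For fixed $m$ and $g$, the assertion ``if $w^m$ is a product of $g$ commutators, then $w^2$ is a product of $\lfloor\Phi(g/m)\rfloor$ commutators'' is a first-order sentence that holds in free groups. This proves the first claim. The surface groups mentioned are elementarily equivalent to non-abelian free groups by~\cite{sela,km:tarski}.

  Now let $G$ be torsion-free hyperbolic, written as a quotient of a finitely generated free group $F$. The canonical representatives of Rips and Sela~\cite[\S4]{rs} give the following. For every $q$ there is $L$ such that every solution in $G$ of a system of $q$ equations $z_i^{\pm1}z_j^{\pm1}z_k^{\pm1}=1$ has a lift to $F$ for which each left-hand side is conjugate to a word of length at most $L$.

  Apply this to a triangulation of the equation $w^m=\prod_{i=1}^g[u_i,v_i]$; below, ``bounded'' means in terms of $G,m,g$. We get a lift $\tilde w$ of $w$ such that $\tilde w^m$ is a product of $g$ commutators and of boundedly many conjugates of words of bounded length. So there is $r\in F$ of bounded length with $\tilde wr\in[F,F]$, and $\|(\tilde wr)^m\|$ is bounded by the rearrangement principle. By Theorem~\ref{thm:main}, $\|(\tilde wr)^2\|$ is bounded. The image of $r$ lies in $[G,G]$ and ranges over a finite set, so $\|w^2\|$ is bounded in $G$.
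\end{proof}

\subsection{Open problems}
The function $\Phi$ is certainly an artefact of our two inductions, and we know no superlinear lower bound for it.
\begin{question}
  Is there a constant $C$ such that $\|w^2\|\le C\scl(w)$ for all $w\in[F,F]$?
\end{question}
A positive answer would yield a constant-factor approximation of $\|w^2\|$ in polynomial time.

Corollary~\ref{cor:powers} limits how far commutator length can drop under taking cubes. It does not decide whether $\|w^3\|<\|w\|$ ever happens, and that part of the problem in~\cite{bfi} remains open. Finally, it would be interesting to know whether the second part of Corollary~\ref{cor:other} can be strengthened to a bound in terms of $G$ and $\scl(w)$ alone.

\end{document}
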